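# Bulk and hard-edge universality for sample covariance matrices under a thin-shell condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chafaï and Tikhomirov located the smallest eigenvalue of a sample covariance matrix with dependent coordinates under a qualitative thin-shell hypothesis. We show that the same hypothesis forces GOE statistics at the scale of individual eigenvalues: the spacing distribution converges to the Gaudin–Mehta law. For all isotropic log-concave vectors, and for i.i.d. entries with only a finite variance, we prove convergence to the $\mathrm{Sine}_1$ process at every fixed bulk energy. For both classes we also prove Edelman's law for the least singular value of square matrices. The main new tool is a central limit theorem that holds simultaneously in all directions of a spectral subspace.

## 1. Introduction

### 1.1 Setting

For each $n$, let $x$ be a random vector in $\mathbb R^n$ with $\mathbb E xx^T=I$. Let $x_1,\dots,x_N$ be independent copies, where $y_n=n/N\to y\in(0,\infty)$. Put
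$$X=N^{-1/2}[x_1,\dots,x_N],\qquad H=XX^T,$$
and let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $H$. We assume throughout:

**(U)** The variables $\langle x,u\rangle^2$, over all $n$ and all unit vectors $u$, are uniformly integrable.

**(T)** $\omega(r):=\sup\mathbb E\big||Px|^2/\operatorname{rank}P-1\big|\to0$ as $r\to\infty$. The supremum is over all $n$ and all orthogonal projections $P$ of rank at least $r$.

Together these form the *weak tail projection property* (WTP) of [8]. There (T) is stated as a one-sided bound in probability. The two forms are equivalent, because $|Px|^2/\operatorname{rank}P$ has mean one and is uniformly integrable by (U).

We single out two subclasses.

**(IID)** The coordinates of $x$ are independent copies of a fixed variable with mean $0$ and variance $1$. This implies WTP [8, Proposition 1.4].

**(Q)** Condition (U) holds, and for some $a\in(0,1)$ and $C$ we have $\omega(r)\le Cr^{-a}$ and
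$$\mathbb P(|Px|^2\le ar)\le Cr^{-2}\qquad\text{whenever }\operatorname{rank}P=r.\tag{1.1}$$

Centered isotropic log-concave vectors satisfy (Q), by the Guédon–Milman inequality [14]:
$$\mathbb P\big(\big||Px|-\sqrt r\big|\ge t\sqrt r\big)\le Ce^{-c\sqrt r\min(t,t^3)}.$$
So does any family with $\|x^TAx-\operatorname{tr}A\|_{L^4}\le C\|A\|_{\rm HS}$ for all symmetric $A$.

### 1.2 Results

Let $\lambda_\pm=(1\pm\sqrt y)^2$. For $E$ in the bulk $(\lambda_-,\lambda_+)$, set
$$\rho(E)=\frac{\sqrt{(\lambda_+-E)(E-\lambda_-)}}{2\pi E},\qquad \Xi_{n,E}=\sum_j\delta_{N\rho(E)(\lambda_j-E)}.$$
Let $\mathrm{Sine}_1$ be the GOE bulk process of intensity one. Let $d$ be a bounded metric for convergence in law of point processes in the vague topology. We write "w.h.p." for "with probability tending to one".

**Theorem A (bulk).** *Assume WTP.*

1. *We have $\int_{\lambda_-}^{\lambda_+}d(\Xi_{n,E},\mathrm{Sine}_1)\,dE\to0$.*
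2. *For every nondegenerate compact interval $J$ in the bulk, the empirical distribution of the gaps $N\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)$, $\lambda_j\in J$, converges weakly in probability to the GOE Gaudin–Mehta law.*
3. *Under (IID) or (Q), and in particular for log-concave vectors, $\Xi_{n,E}\Rightarrow\mathrm{Sine}_1$ for every fixed $E\in(\lambda_-,\lambda_+)$.*

At the hard edge WTP alone cannot suffice, since it allows $x=0$ with probability $n^{-1/2}$. We add the usual nondegeneracy condition on sparse vectors.

**(S)** For some $c>0$, w.h.p. $|Xv|\ge c|v|$ for all $v$ with at most $cN$ nonzero coordinates.

For $N=n$, condition (S) is known for centered isotropic log-concave vectors, by the restricted isometry theorem of [2]. It is known under (IID) by the estimate for compressible vectors in [21].

**Theorem B (hard edge).** *Let $N=n$ and assume WTP and (S). In particular, $x$ may be centered log-concave or (IID). For each $p$, the vector $(n^2\lambda_1,\dots,n^2\lambda_p)$ has the same limit law as for Gaussian entries. In particular, for $t\ge0$,*
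$$\mathbb P\big(n\,s_{\min}([x_1,\dots,x_n])^2\le t\big)\to1-e^{-t/2-\sqrt t}.$$

Both theorems rest on the next one. Let $\varphi(\xi)=\mathbb Ee^{i\langle\xi,x\rangle}$. Write $v_S$ for the vector $v$ with its coordinates outside $S$ set to zero.

**Theorem C (spectral subspaces).** *Assume WTP. Let $E\in(\lambda_-,\lambda_+)$, or let $E=0$ and $y=1$. For all $\varepsilon,T>0$ there are $\beta,\delta>0$ such that the following hold w.h.p.*

1. *$|\varphi(\xi)-e^{-|\xi|^2/2}|\le\varepsilon$ for **every** $\xi$ with $|\xi|\le T$ in the spectral subspace of $XX^T$ for $[E-\delta,E+\delta]$.*
2. *$|v_S|^2\le\varepsilon$ for every unit $v$ in the corresponding spectral subspace of $X^TX$ and every $S$ with $|S|\le\beta N$. When $E=0$, this part also assumes (S).*

Sudakov's theorem [24] says that a thin-shell measure is nearly Gaussian in a uniformly random direction. Theorem C gives this for the eigenvectors of the sample itself, which have no rotational invariance.

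### 1.3 Previous results

For log-concave columns, Pajor and Pastur [18] proved the Marchenko–Pastur law, and Chafaï and Tikhomirov [8] proved convergence of the extreme eigenvalues. Bao and Xu [5] proved rigidity, and the Tracy–Widom law in the unconditional case.

Under optimal concentration of quadratic forms, Fan, Ma, Paquette and Wang [13] and Ma and Misiakiewicz [17] proved local laws, and Chen and Lyu [10] proved the Tracy–Widom law. These three papers allow general population covariances. They do not identify bulk or hard-edge statistics.

For independent entries, bulk universality of covariance matrices was proved under high-moment or tail assumptions in [12, 19, 26]. For Wigner matrices, Aggarwal [3] reached $2+\varepsilon$ moments. Johansson [15] treated finite variance for complex Wigner matrices with a Gaussian component.

At the hard edge, Tao and Vu [25] extended Edelman's Gaussian law [11] to independent entries with a sufficiently high moment. Lower bounds on the least singular value are known for log-concave columns [1] and for finite-variance entries [21].

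To my knowledge, Theorems A and B are new both for log-concave vectors and for i.i.d. entries of finite variance. They assert convergence in law, without rates. I do not know whether part 3 of Theorem A holds under WTP alone.

### 1.4 Method and main external input

By Theorem C, one column can be replaced by a Gaussian column with error $o(1)$. This is far too weak for a Lindeberg replacement of all $N$ columns. However, one Gaussian column and exchangeability together yield the microscopic loop equations. We then apply a recent uniqueness theorem.

A *Nevanlinna function* is a holomorphic map $s:\mathbb C_+\to\mathbb C_+\cup\mathbb R$, extended by $s(\bar w)=\overline{s(w)}$. It is *particle-generated* if its representing measure is a locally finite sum of unit masses, with repetitions allowed.

**Theorem BH** (Bourgade–Huang [7, Theorem 1.5], with $\beta=1$). *Let $s$ be a random particle-generated Nevanlinna function whose values have finite moments of all orders. Suppose that for all $p\ge0$ and $w,w_1,\dots,w_p\in\mathbb C\setminus\mathbb R$,*
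$$\mathbb E\Big[\big(s(w)^2+1+s'(w)\big)\prod_ls(w_l)+2\sum_l\partial_{w_l}\Big(\frac{s(w)-s(w_l)}{w-w_l}\Big)\prod_{k\ne l}s(w_k)\Big]=0.$$
*Then the poles of $s$ form the GOE bulk process of intensity $1/\pi$.*

Difference quotients are extended holomorphically to the diagonal. Theorems B and C do not use Theorem BH.

## 2. Preliminaries

We write $\|A\|$ and $\|A\|_1$ for the operator and trace norms. A positive semidefinite matrix is the integral of its spectral projections $1_{(t,\infty)}(A)$ over $0<t<\|A\|$. Treating positive and negative parts separately, we get for real symmetric $A$ and any $r$,
$$\mathbb E|x^TAx-\operatorname{tr}A|\le\omega(r)\|A\|_1+4r\|A\|.\tag{2.1}$$
Under (Q), the same argument gives
$$\mathbb E|x^TAx-\operatorname{tr}A|\le C\|A\|(\operatorname{rank}A)^{1-a}.\tag{2.2}$$
For complex symmetric matrices we apply these bounds to the real and imaginary parts. By (U) and convexity, the variables $x^TAx/\operatorname{tr}A$ with $A\succeq0$ are uniformly integrable.

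Let $m$ be the Stieltjes transform of the Marchenko–Pastur law, and let $\sigma=ym$. It satisfies the equivalent equations
$$z\sigma^2+(z+y-1)\sigma+y=0,\qquad \frac1{1+\sigma}=1-y-z\sigma,\qquad z=-\frac1m+\frac1{1+\sigma}.\tag{2.3}$$
In the bulk, $\operatorname{Im}\sigma(E)=\pi\rho(E)$.

Put $H^{(i)}=H-x_ix_i^T/N$. For $z\in\mathbb C_+$ define
$$s=\tfrac1N\operatorname{tr}(H-z)^{-1},\qquad s^{(i)}=\tfrac1N\operatorname{tr}(H^{(i)}-z)^{-1},\qquad q_i=\tfrac1Nx_i^T(H^{(i)}-z)^{-1}x_i.$$
The Sherman–Morrison formula gives
$$s-s^{(i)}=-\frac{q_i'}{N(1+q_i)},\qquad |s-s^{(i)}|\le\frac1{N\operatorname{Im}z},\tag{2.4}$$
$$R_i:=\frac1{1+q_i}=1-\tfrac1Nx_i^T(H-z)^{-1}x_i=-zh_i,\qquad h_i:=\big((X^TX-z)^{-1}\big)_{ii}.\tag{2.5}$$
In particular, $|R_i|\le|z|/\operatorname{Im}z$ and
$$\tfrac1N\sum_iR_i=1-y_n-zs.\tag{2.6}$$

## 3. Proof of Theorem C

We first show that all non-Gaussian behaviour of marginals is detected by $e^{o(n)}$ deterministic vectors. We then show that approximate eigenvectors are nearly orthogonal to any family of that size.

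### 3.1 The Stein defect has small entropy

Define $\Psi(\xi)=\nabla\varphi(\xi)+\varphi(\xi)\xi\in\mathbb C^n$. It vanishes identically for the standard Gaussian. By Bessel's inequality, $|\Psi(\xi)|\le1+|\xi|$.

**Lemma 3.1.** *For fixed $T,\varepsilon>0$, the set $\{\Psi(\xi):|\xi|\le T\}$ has an $\varepsilon$-net of cardinality $e^{o(n)}$.*

The use of low-entropy sets of gradients is inspired by [9]. The packing step below is the Gaussian shift argument familiar from the dual Sudakov inequality and from [16].

*Proof.* Let $B=\{|x|^2\le2n\}$, so that $\mathbb P(B)\to1$. Define entire functions on $\mathbb C^n$ by
$$\tilde\varphi(\zeta)=\mathbb E1_Be^{i\zeta\cdot x},\qquad F(\zeta)=\nabla\tilde\varphi(\zeta)+\tilde\varphi(\zeta)\zeta.$$
By Bessel's inequality, $F-\Psi\to0$ uniformly on the real ball of radius $T$.

Fix $L$. Let $Z=Ln^{-1/2}(g+ig')$, where $g,g'$ are independent standard Gaussian vectors. We claim that
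$$F(\xi+Z)-F(\xi)\to0\quad\text{in probability, uniformly for real }|\xi|\le T.\tag{3.1}$$

Put $\tau=2L^2/n$ and $\psi(x)=1_Be^{i\xi\cdot x}$, and let $x'$ be an independent copy of $x$. We have $\mathbb E_Z\,e^{iZ\cdot x}\overline{e^{iZ\cdot x'}}=e^{\tau\langle x,x'\rangle}$, and homogeneous polynomials in $Z$ of different degrees are orthogonal. Therefore
$$\mathbb E|\tilde\varphi(\xi+Z)-\tilde\varphi(\xi)|^2=\mathbb E\,\psi(x)\overline{\psi(x')}\big(e^{\tau\langle x,x'\rangle}-1\big),$$
$$\mathbb E|\nabla\tilde\varphi(\xi+Z)-\nabla\tilde\varphi(\xi)-\nabla^2\tilde\varphi(\xi)Z|^2=\mathbb E\,\psi(x)\overline{\psi(x')}\langle x,x'\rangle\big(e^{\tau\langle x,x'\rangle}-1-\tau\langle x,x'\rangle\big).$$

Let $t=1_B(x)1_B(x')\langle x,x'\rangle/\sqrt n$. Then $|t|\le2\sqrt n$, and $t^2$ is uniformly integrable by (U). The two right sides are at most $C_L\mathbb E|t|/\sqrt n$ and $C_L\mathbb E[t^2|t|/\sqrt n]$, respectively. Both tend to zero.

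Next let
$$D=\nabla^2\tilde\varphi(\xi)+\tilde\varphi(\xi)I=-\mathbb E\,\psi(x)(xx^T-I).$$
If $A$ is the real or imaginary part of $D$, then $\|A\|\le2$, and (2.1) gives
$$\|A\|_{\rm HS}^2\le\mathbb E|x^TAx-\operatorname{tr}A|=o(n).$$
So $\mathbb E|DZ|^2=\tau\|D\|_{\rm HS}^2\to0$. Now $F(\xi+Z)-F(\xi)$ is the sum of the gradient remainder above, $DZ$, and $(\tilde\varphi(\xi+Z)-\tilde\varphi(\xi))(\xi+Z)$. Since $|Z|$ is tight, (3.1) follows.

Suppose that $\Psi(\xi_1),\dots,\Psi(\xi_M)$ are $\varepsilon$-separated, with $|\xi_j|\le T$. The sets $A_j=\{\zeta:|F(\zeta)-\Psi(\xi_j)|<\varepsilon/2\}$ are disjoint, and $\mathbb P(\xi_j+Z\in A_j)\ge1/2$ for large $n$. The density of the law of $\xi_j+Z$ with respect to that of $Z$ has second moment $e^{n|\xi_j|^2/L^2}$. By Cauchy–Schwarz,
$$\mathbb P(Z\in A_j)\ge\tfrac14e^{-nT^2/L^2}.$$
Hence $M\le4e^{nT^2/L^2}$. Since $L$ is arbitrary, the lemma follows. ∎

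### 3.2 Two ways of discarding columns

In the next two proofs we inspect the columns in order and accept or reject each one. We write $H_k$ for the sum of $x_ix_i^T/N$ over accepted $i\le k$, and $\mathbb E_k$ for expectation given $x_1,\dots,x_k$. The first lemma is a variant of the barrier method of [6, 23, 8].

**Lemma 3.2.** *There is a random set $S_*$, with $|S_*|/N\to0$ in probability, such that $|Xv|^2\le(8y_n+3)|v|^2$ for all $v$ vanishing on $S_*$.*

*Proof.* Let
$$b_k=8y_n+3k/N,\qquad \Phi_k=\operatorname{tr}(b_k-H_k)^{-1},\qquad Q_k=(b_k-H_{k-1})^{-1}.$$
Accept $x_k$ if $x_k^TQ_kx_k\le N/2$ and $x_k^TQ_k^2x_k\le N^{5/4}$. Let $S_*$ be the set of rejected indices. By induction, $H_k\prec b_k$ for all $k$.

Put $D_k=x_k^TQ_k^2x_k/N$ if $x_k$ is accepted, and $D_k=0$ otherwise. We have $\operatorname{tr}Q_k\le\Phi_{k-1}-3\operatorname{tr}Q_k^2/N$. Sherman–Morrison gives $\Phi_k\le\operatorname{tr}Q_k+2D_k$. Hence
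$$\Phi_k-\Phi_{k-1}\le2(D_k-\mathbb E_{k-1}D_k)-\operatorname{tr}Q_k^2/N.$$
Since $\Phi_0=N/8$, this gives $\sum_k\mathbb E\operatorname{tr}Q_k^2\le N^2$. Since $0\le D_k\le N^{1/4}$, Doob's inequality also gives $\max_k\Phi_k\le N/4$ w.h.p.

If $\Phi_{k-1}\le N/4$, then by (2.1) and Markov's inequality the conditional probability of rejection is at most
$$N^{-5/4}\operatorname{tr}Q_k^2+\omega(r)+16r\|Q_k\|/N.$$
So the expected number of rejections at such steps is at most $N^{3/4}+N\omega(r)+16r\sqrt N$. Since $r$ is arbitrary, this is $o(N)$. ∎

The second lemma is an isotropic law with exponentially small failure probability. Discarding columns is what makes this possible under WTP. The proof follows a martingale along a characteristic, as in [22].

**Lemma 3.3.** *Fix $z\in\mathbb C_+$ and $\varepsilon,\beta>0$. There is $c>0$ such that the following holds for large $n$. Let $w$ be a deterministic unit vector, and let $S$ be a deterministic set with $|S|\le cN$. With probability at least $1-e^{-cN}$ there is $S'\subset S^c$ with $|S'|\le\beta N$ such that $\tilde H=N^{-1}\sum_{i\notin S\cup S'}x_ix_i^T$ satisfies*
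$$|\operatorname{tr}A(\tilde H-z)^{-1}-m(z)|\le\varepsilon\qquad\text{for }A=ww^T\text{ and }A=I/n.$$

*Proof.* Constants $C$ depend only on $z$ and $y$. Let $\alpha=1/(1+\sigma(z))$ and $z_k=z-(1-k/N)\alpha$. Then $\operatorname{Im}z_k\ge\operatorname{Im}z$, and $z_0=-1/m(z)$ by (2.3). Define
$$G_k=(H_{k-1}-z_k)^{-1},\qquad p_k=x_k^TG_kx_k/N,\qquad Y_k(A)=x_k^TG_kAG_kx_k.$$
Let $f_k(A)=\operatorname{tr}A(H_k-z_k)^{-1}$, so that $f_0(A)=m(z)$.

Fix a small $\theta>0$. Accept $x_k$ if $k\notin S$, $|p_k-\operatorname{tr}G_k/N|\le\theta$, and $|Y_k(A)|\le M$ for both choices of $A$. Let $\chi_k$ be the indicator of acceptance.

The variable $|Y_k(A)|$ is bounded by a positive quadratic form in $x_k$ of trace at most $(\operatorname{Im}z)^{-2}$. By uniform integrability and (2.1), we can choose $M=M(\theta)$ so that for large $n$,
$$\mathbb E_{k-1}\big[(1+|Y_k(A)|)(1-\chi_k)\big]\le\theta\qquad(k\notin S).\tag{3.2}$$

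Apply Azuma's inequality to the conditionally centered versions of the bounded variables $\chi_k$, $\chi_kY_k(A)$ and $\chi_k|Y_k(A)|$. For some $c\in(0,\theta)$, with probability at least $1-e^{-cN}$, all their partial sums have modulus at most $\theta N$. On this event at most $2\theta N$ indices outside $S$ are rejected, and $\sum_k\chi_k|Y_k(A)|\le CN$.

The resolvent identity and Sherman–Morrison give
$$f_k(A)-f_{k-1}(A)=\frac1N\Big(\alpha\,\mathbb E_{k-1}Y_k(A)-\frac{\chi_kY_k(A)}{1+p_k}\Big)+O(N^{-2}).$$
Let $\Delta_k=\max_A|f_k(A)-m(z)|$. As in (2.5), $|1+p_k|^{-1}\le C$. So for large $n$, an accepted column satisfies
$$|(1+p_k)^{-1}-\alpha|\le C|p_k-\sigma(z)|\le C(\theta+\Delta_{k-1}).$$
Sum the increments, using (3.2), the martingale bounds and $|S|\le\theta N$. This gives
$$\Delta_k\le C\theta+\frac CN\sum_{j\le k}\sum_A\chi_j|Y_j(A)|\,\Delta_{j-1}.$$
The discrete Gronwall inequality yields $\Delta_N\le C\theta$. Take $\theta$ small. ∎

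Since $\beta$ is arbitrary, Lemma 3.3 and the rank-one bound in (2.4) imply the Marchenko–Pastur law: $s\to\sigma$ in probability, locally uniformly on $\mathbb C_+$.

### 3.3 Approximate singular vectors

Write $\mathbf X=\begin{pmatrix}0&X\\X^T&0\end{pmatrix}$, and use the same notation for column submatrices of $X$.

**Proposition 3.4.** *Let $E$ be as in Theorem C. Let $\mathcal C_n$ be a deterministic set of $e^{o(n)}$ unit vectors in $\mathbb R^n$. For each $\varepsilon>0$ there are $\beta,\eta>0$ such that the following holds w.h.p. Every real $U=(u,v)$ with $|u|,|v|\le1$ and $|(\mathbf X-\sqrt E)U|\le\eta$ satisfies*
$$\max_{w\in\mathcal C_n}|\langle u,w\rangle|\le\varepsilon,\qquad\max_{|S|\le\beta N}|v_S|^2\le\varepsilon.$$
*When $E=0$, the second bound assumes (S).*

*Proof.* Constants $c,C$ do not depend on the small parameter $\eta$. For $t>0$, put $\zeta_t=\sqrt E+(1+i)t$. Then $\zeta_t^2\in\mathbb C_+$, and $\operatorname{Im}[\zeta_tm(\zeta_t^2)]$ has a finite positive limit as $t\downarrow0$. For $E=0$, this holds because $\zeta m(\zeta^2)$ is the Stieltjes transform of the semicircle law.

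For a column submatrix $\tilde X$ and $W=(w,0)$, we have
$$t\,|(\tilde{\mathbf X}-\zeta_t)^{-1}W|^2=\operatorname{Im}\big[\zeta_t\,w^T(\tilde X\tilde X^T-\zeta_t^2)^{-1}w\big].$$
For small $t$, the conclusion of Lemma 3.3 at $z=\zeta_t^2$ therefore gives
$$ct^{-1/2}\le|(\tilde{\mathbf X}-\zeta_t)^{-1}W|\le Ct^{-1/2}.\tag{3.3}$$

*Step 1: a union bound.* Given $\beta_l>0$, there is $\beta_{l+1}\in(0,\beta_l/2]$ such that w.h.p. the following holds.

> For every $S$ with $|S|\le2\beta_{l+1}N$, every unit $w\in\mathcal C_n\cup\operatorname{span}(x_i:i\in S)$, and each $t\in\{\eta,\sqrt\eta\}$, there is $S'\subset S^c$ with $|S'|\le\beta_lN$ such that (3.3) holds after deleting the columns in $S\cup S'$.

Indeed, the event in Lemma 3.3 depends only on the columns outside $S$. Condition on the columns in $S$, and take an $\eta$-net of the unit sphere of their span with at most $(3/\eta)^{|S|}$ points. Moving $w$ by $\eta$ changes the middle term of (3.3) by at most $1$, which is absorbed in the constants. If $\beta_{l+1}$ is small, the exponential bound of Lemma 3.3 beats the number of sets $S$, net points and elements of $\mathcal C_n$.

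Start from a small constant $\beta_1$, iterate $L=\lceil\eta^{-2}\rceil$ times, and set $\beta=\beta_{L+1}$. Work on the intersection of these $L$ events with $\{|S_*|\le\beta N\}$.

*Step 2: choosing a scale.* Given $U=(u,v)$, order the indices by decreasing $|v_i|$. Let $T_l$ consist of the first $\lfloor\beta_{l+1}N\rfloor$ indices, and $J_l$ of the next $\lfloor\beta_lN\rfloor$. Each index lies in at most two of the sets $J_l$. So $|v_{J_l}|^2\le2\eta^2$ for some $l\le L$.

Take $S=T_l\cup S_*$. Every $S'\subset S^c$ with $|S'|\le\beta_lN$ has $|v_{S'}|\le|v_{J_l}|$. By Lemma 3.2, $|Xv_{S'}|\le C\eta$. Delete the columns in $S\cup S'$ from $X$ and the corresponding coordinates from $v$. For $t\ge\eta$ we obtain
$$(\tilde{\mathbf X}-\zeta_t)\tilde U=-(Xv_S,0)+O(t),\tag{3.4}$$
where the error is in Euclidean norm.

*Step 3: conclusion.* If $Xv_S\neq0$, use Step 1 with $w=Xv_S/|Xv_S|$ and $t=\eta$. Apply the resolvent, whose norm is at most $1/\eta$, to (3.4). The lower bound in (3.3) gives
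$$|Xv_S|\le C\sqrt\eta.$$
Next use Step 1 with $w\in\mathcal C_n$ and $t=\sqrt\eta$. By (3.4) and the upper bound in (3.3),
$$|\langle u,w\rangle|\le|(\tilde{\mathbf X}-\zeta_t)\tilde U|\cdot|(\tilde{\mathbf X}-\zeta_t)^{-1}W|\le C\eta^{1/4}.$$
If $E>0$, then $\sqrt E\,|v_S|^2\le\langle u,Xv_S\rangle+\eta\le C\sqrt\eta$. If $E=0$, then (S) gives $|v_S|\le C\sqrt\eta$. Finally, $S$ contains the $\lfloor\beta N\rfloor$ largest coordinates of $v$. Take $\eta$ small. ∎

**Proof of Theorem C.** For small $\delta$, any unit vector in either spectral subspace is a component of a vector $U$ as in Proposition 3.4. For $E>0$, pair $u$ with $v=X^TH^{-1/2}u$. For $E=0$, use $(u,0)$ or $(0,v)$. This proves part 2.

For part 1, let $\mathcal C_n$ consist of the normalized nonzero real and imaginary parts of the net in Lemma 3.1. Then every unit $u$ in the spectral subspace satisfies $|u\cdot\Psi(\xi)|\le(3+2T)\varepsilon$ for all $|\xi|\le T$. Since
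$$\frac d{dt}\big[e^{t^2/2}\varphi(tu)\big]=e^{t^2/2}\,u\cdot\Psi(tu),$$
we get $|\varphi(tu)-e^{-t^2/2}|\le T(3+2T)\varepsilon$ for $|t|\le T$. Rescale $\varepsilon$. ∎

Theorem C also applies after deleting a fixed number of specified columns, since the normalization changes only by a factor $1+O(1/N)$.

## 4. A weak local law at the microscopic scale

For $z=E+iK/N$, define
$$e_n(E,K)=\mathbb E\min\big\{1,\ |s(z)-\sigma(E)|+|q_N(z)-\sigma(E)|\big\}.$$

**Proposition 4.1.**

*(a) Under WTP, $\lim_{K\to\infty}\limsup_n\int_Je_n(E,K)\,dE=0$ for each compact interval $J$ in the bulk.*

*(b) Under (IID) or (Q), $\lim_{K\to\infty}\limsup_ne_n(E,K)=0$ for each $E$ in the bulk.*

Both parts use the functions
$$h=\frac1N\sum_ih_i=s+\frac{y_n-1}z,\qquad f=-\frac1{z(1+s)}.$$
Each maps $\mathbb C_+$ to itself and is asymptotic to $-1/z$ at infinity. So each is the Stieltjes transform of a probability measure. Moreover,
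$$h-f=\frac{zs^2+(z+y_n-1)s+y_n}{z(1+s)}.$$
Let $\operatorname{Re}z$ lie in a compact part of the bulk, and let $0<\operatorname{Im}z\le\eta_0$ for a small constant $\eta_0$. One root of the numerator is then $\sigma(z)+o(1)$, and the other has imaginary part at most $-c$. Since $\operatorname{Im}s\ge0$, it follows that
$$|s-\sigma(z)|\le C|h-f|+o(1)\qquad(n\to\infty).\tag{4.1}$$

### Proof of (a)

Errors from the roughly $\log N$ dyadic scales cannot be summed, because (T) has no rate. We use instead Kolmogorov's weak-$L^1$ inequality for the Hilbert transform. If $F$ is the Stieltjes transform of a finite signed measure, then $\operatorname{Re}F(\cdot+i\eta)$ is, up to sign, the Hilbert transform of $\operatorname{Im}F(\cdot+i\eta)$. So
$$|\{E:|\operatorname{Re}F(E+i\eta)|>t\}|\le\frac Ct\int_{\mathbb R}|\operatorname{Im}F(E+i\eta)|\,dE.\tag{4.2}$$

In this proof $\eta=K/N$, functions are evaluated at $z=E+i\eta$, and $o(1)$ refers to $n\to\infty$ followed by $K\to\infty$. Let $J'$ be a compact bulk interval containing $J$ in its interior.

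*Step 1: $q_i$ is close to $s$.* The matrix $A_E=N^{-1}\operatorname{Im}(H^{(i)}-z)^{-1}$ is positive semidefinite, with $\|A_E\|\le1/K$ and $\int\operatorname{tr}A_E\,dE=\pi y_n$. Since $\mathbb E\operatorname{tr}H^{(i)}\le n$, we also have $\mathbb E\int_{|E|>B}\operatorname{tr}A_E\,dE\le C/B$. By (2.1), for any $r$ and $B\ge1$,
$$\mathbb E\int_{\mathbb R}|\operatorname{Im}(q_i-s^{(i)})|\,dE\le\pi y_n\omega(r)+\frac{8rB}K+\frac CB.$$
So the left side is $o(1)$. Put
$$d_i=|\operatorname{Im}(q_i-s)|+\min(1,|q_i-s|),\qquad\bar d=\frac1N\sum_id_i.$$
By (4.2) and (2.4), $\mathbb E\int_{J'}\bar d\,dE=o(1)$.

*Step 2: a one-sided equation.* Fix $\varepsilon\in(0,1/2)$. Cover $J'$ by finitely many windows and apply Theorem C(2) to the spectral decomposition of $h_i$. There is $\beta>0$ such that w.h.p.
$$\frac1N\sum_{i\in S}\operatorname{Im}h_i\le\varepsilon\operatorname{Im}h+C_\varepsilon\eta\qquad(E\in J',\ |S|\le\beta N).\tag{4.3}$$
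We claim that on this event, for a small $\theta=\theta(\varepsilon)$ and large $n$,
$$\operatorname{Im}(h-f)\le C\varepsilon+\bar d/\theta.\tag{4.4}$$
Since $\operatorname{Im}h=\operatorname{Im}s+O(\eta)$ and $\operatorname{Im}f\ge0$, this is clear if $\operatorname{Im}s\le\varepsilon$ or $\bar d\ge\theta\operatorname{Im}s$.

Otherwise, all but $\beta N$ indices satisfy $d_i\le(\theta/\beta)\operatorname{Im}s$. If $\theta\le\beta/2$, these indices have $\operatorname{Im}q_i\ge\frac12\operatorname{Im}s$, and so $|h_i|\le C/\operatorname{Im}s$. Then (4.3) forces $\operatorname{Im}s\le C$. For small $\theta$, the same indices therefore satisfy $|q_i-s|\le C\theta/\beta$, and
$$|h_i-f|\le C\varepsilon^{-2}|q_i-s|\le\varepsilon.$$
A second use of (4.3) proves (4.4).

Since $\int\operatorname{Im}h\,dE=\pi$ always, Step 1 and (4.4) give $\mathbb E\int_{J'}(\operatorname{Im}(h-f))_+\,dE=o(1)$.

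*Step 3: the full equation.* By the Marchenko–Pastur law, the measures representing $h$ and $f$ have the same weak limit. Hence
$$\int\psi\,\operatorname{Im}(h-f)\,dE\to0\quad\text{in probability, for each }\psi\in C_0(\mathbb R).\tag{4.5}$$
Let $0\le\chi\le1$ be continuous, supported in $J'$, and equal to one near $J$. Step 2 and (4.5) give $\mathbb E\int\chi|\operatorname{Im}(h-f)|\,dE=o(1)$.

By Kolmogorov's inequality, the Hilbert transform of $\chi\operatorname{Im}(h-f)$ tends to zero in measure. The Hilbert transform of $(1-\chi)\operatorname{Im}(h-f)$ tends to zero in probability at each point of $J$, by (4.5). Thus $h-f\to0$ in $dE\otimes\mathbb P$-measure on $J$. Now (4.1) and Step 1 prove (a). ∎

### Proof of (b)

*Step 1: (1.1) holds under (IID).* Symmetrizing with an independent copy, write the coordinates as $a_\alpha+\epsilon_\alpha d_\alpha$. Here the pairs $(a_\alpha,d_\alpha)$ are i.i.d., $\mathbb Ed_\alpha^2=1/2$, and the $\epsilon_\alpha$ are independent signs. Choose $M$ with $\mathbb Ed_\alpha^21_{|d_\alpha|\le M}\ge1/4$.

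Condition on everything except the signs with $|d_\alpha|\le M$. Then $|Px|$ is a convex $M$-Lipschitz function of these signs. Its conditional second moment is at least $\sum_\alpha P_{\alpha\alpha}d_\alpha^21_{|d_\alpha|\le M}$. By Hoeffding's inequality, this sum exceeds $r/8$ except with probability $e^{-cr}$. Talagrand's convex concentration inequality now gives (1.1), with an exponential bound.

*Step 2: the induction events.* Fix a small $\varepsilon>0$, and let $K_j=2^jK$. Let $B_j$ be the event that $|s(z)-\sigma(z)|\le\varepsilon$ at all points $z=E+iK_l/N$ with $l\ge j$ and $K_l\le N$. Let $j_*$ be the first index with $K_{j_*}\ge\eta_0N$. By the Marchenko–Pastur law, $B_{j_*}$ holds w.h.p.

Fix $j<j_*$, and write $\kappa=K_j$ and $z=E+i\kappa/N$. On $B_{j+1}$, Harnack's inequality gives $c\le\operatorname{Im}s(E+it/N)\le C$ for $\kappa\le t\le N$. Let $\mathcal N(t)$ count the eigenvalues within $t/N$ of $E$. Then
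$$\mathcal N(t)\le Ct\quad(t\ge\kappa),\qquad\mathcal N(t)\ge ct\quad(C\kappa\le t\le cN).\tag{4.6}$$
The upper bound is immediate. The lower bound follows from
$$\operatorname{Im}s(E+it'/N)\le\mathcal N(t)/t'+Ct'/t,$$
with $t'$ a small multiple of $t$. The constants do not depend on $\eta_0$, so we may take $\eta_0$ small relative to them.

Call a matrix *regular* if it satisfies (4.6). For large $K$, interlacing shows that deleting a row or a column of $X$ preserves regularity, after adjusting the constants. So does passing from $XX^T$ to $X^TX$.

*Step 3: large values of $h_i$.* Condition on a regular $H^{(i)}$. Let $P$ be its spectral projection onto the eigenvalues within $t\kappa/N$ of $E$, where $C\le t\le cN/\kappa$. Then $\operatorname{Im}q_i\ge|Px_i|^2/(2t^2\kappa)$. By (1.1) and (4.6), $|h_i|\le Ct$ except with probability $C(t\kappa)^{-2}$. Also $|h_i|\le N/\kappa$ always. Integrating the tail, we get for a constant $C_1$,
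$$\mathbb E\big[|h_i|;\ |h_i|>C_1,\ H^{(i)}\text{ regular}\big]\le C\kappa^{-2}.\tag{4.7}$$

*Step 4: concentration of $q_i$.* We claim that
$$|q_i-s^{(i)}|\le C\zeta_i+r_i,\qquad\mathbb E[r_i;\ H^{(i)}\text{ regular}]\le C\kappa^{-c},\tag{4.8}$$
where $r_i,\zeta_i\ge0$, the variable $\zeta_i$ does not depend on the scale $j$, and $\mathbb E\zeta_i\to0$. Write $G=(H^{(i)}-z)^{-1}$.

Under (Q), take $\zeta_i=0$. Split $G/N$ dyadically according to the distance of the eigenvalue from $E$. The $l$-th piece has rank at most $C2^l\kappa$ and norm at most $C/(2^l\kappa)$. Summing (2.2) over $l\ge0$ proves (4.8).

Under (IID), the off-diagonal part of $q_i$ has conditional $L^2$ norm at most $C\|G\|_{\rm HS}/N\le C\kappa^{-1/2}$. It remains to treat
$$N^{-1}\sum_\alpha G_{\alpha\alpha}(x_{i\alpha}^2-1).$$
The rows are also i.i.d., so Step 3 applied to the transpose gives (4.7) with $G_{\alpha\alpha}$ in place of $h_i$. Thus the terms with $|G_{\alpha\alpha}|>C_1$ contribute $O(\kappa^{-2})$ in $L^1$.

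In the other terms, split $x_{i\alpha}^2$ according to whether $|x_{i\alpha}|\le N^{1/4}$, and center both parts. The bounded parts contribute $O(N^{-1/4})=O(\kappa^{-1/4})$ in $L^2$. The remaining parts contribute at most $C_1\zeta_i$, where
$$\zeta_i=\frac1N\sum_\alpha\Big(x_{i\alpha}^21_{|x_{i\alpha}|>N^{1/4}}+\mathbb Ex_{i\alpha}^21_{|x_{i\alpha}|>N^{1/4}}\Big).$$
This proves (4.8).

*Step 5: closing the induction.* On $B_{j+1}$ we have $|f|\le C$. Since $h_i-f=zh_if(q_i-s)$,
$$|h_i-f|\le C|q_i-s|+C|h_i|1_{|h_i|>C_1}.$$
Average over $i$, and use (2.4), (4.1), (4.7) and (4.8). With $\bar\zeta=N^{-1}\sum_i\zeta_i$, Markov's inequality gives, for large $n$,
$$\mathbb P\big(B_{j+1}\setminus B_j,\ \bar\zeta\le c\varepsilon\big)\le C\varepsilon^{-1}K_j^{-c}.$$
The event $\{\bar\zeta\le c\varepsilon\}$ does not depend on $j$ and holds w.h.p. Summing over $j$ gives $\limsup_n\mathbb P(B_0^c)\le C\varepsilon^{-1}K^{-c}$. Together with (4.8) at $j=0$, this proves (b). ∎

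## 5. Identification of the bulk limit

**Proposition 5.1.** *Assume WTP, and let $E_n\to E\in(\lambda_-,\lambda_+)$. Suppose that $\limsup_ne_n(E_n,K)\to0$ as $K\to\infty$ along some sequence $\mathcal K$. Then $\Xi_{n,E_n}\Rightarrow\mathrm{Sine}_1$. The same statement holds along any subsequence of $n$.*

*Proof.* Write $\sigma=\sigma(E)$. The parameters $K,L$ always belong to $\mathcal K$. Let $\mathsf s_n,\mathsf s_n^\circ,\mathsf q_n,\mathsf R_n$ be the functions $s,s^{(N)},q_N,R_N$ in the variable $w$, where $z=E_n+w/N$.

The Nevanlinna functions with $|F(iK)|\le C$ form a compact set for locally uniform convergence. So the hypothesis makes $(\mathsf s_n^\circ,\mathsf q_n)$ tight. Pass to a subsequence along which this pair converges in law to $(\mathsf s^\circ,\mathsf q)$.

Both $\mathsf s^\circ(iK)$ and $\mathsf q(iK)$ tend to $\sigma$ in probability as $K\to\infty$. In particular, $\mathsf q$ is almost surely not a real constant, so $\operatorname{Im}\mathsf q>0$ on $\mathbb C_+$. By (2.4), $\mathsf R_n$ and $\mathsf s_n$ converge jointly with the pair to
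$$\mathsf R=\frac1{1+\mathsf q},\qquad\mathsf s=\mathsf s^\circ-\frac{\mathsf q'}{1+\mathsf q}.$$
Also $|\mathsf s(iK)-\mathsf s^\circ(iK)|\le1/K$.

Locally uniform convergence implies vague convergence of the representing measures. So $\mathsf s$ is particle-generated, and its poles are the limit of the points $\hat\lambda_j=N(\lambda_j-E_n)$. We now verify the hypotheses of Theorem BH.

*Step 1: one column may be taken Gaussian.* We claim that replacing $x_N$ by an independent standard Gaussian vector $g$ does not change the limit law of $(\mathsf s_n^\circ,\mathsf q_n)$.

Let $\mu_j$ be the rescaled eigenvalues of $H^{(N)}$, and let $t_j$ be the coordinates of the last column in an eigenbasis of $H^{(N)}$. Then
$$\mathsf q_n(w)-\mathsf s_n^\circ(w)=\big[\mathsf q_n(iK)-\mathsf s_n^\circ(iK)\big]+\sum_j(t_j^2-1)\Big(\frac1{\mu_j-w}-\frac1{\mu_j-iK}\Big).$$
For large $K$ the bracket is small in probability in both models. For $x_N$ this is the hypothesis. For $g$ the bracket is conditionally centered, with variance $2\operatorname{Im}\mathsf s_n^\circ(iK)/K$.

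For fixed $K$, the terms with $|\mu_j|>L$ have conditional $L^1$ norm at most $C_{w,K}\operatorname{Im}\mathsf s_n^\circ(iL)/L$. This is small in probability for large $L$.

The number of remaining terms is tight. By Theorem C(1) for $H^{(N)}$ and Lévy's continuity theorem, the conditional joint law of their $t_j$ is asymptotically standard Gaussian. So the two models have the same limiting finite-dimensional distributions. Both are tight, and the claim follows.

*Step 2: integration by parts in that column.* Let $\Phi$ be a smooth compactly supported function of finitely many values $\mathsf s(w_l)$, $w_l\in\mathbb C_+$. Add the conjugate points to the list $(w_l)$, and let $\Phi_l$ be the corresponding Wirtinger derivatives. Fix $w$ in this list. For $F$ holomorphic on $\mathbb C\setminus\mathbb R$, put
$$\mathcal D_\Phi F=F'(w)\Phi+2\sum_l\Phi_l\,\partial_{w_l}\frac{F(w)-F(w_l)}{w-w_l}.$$

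In the model with last column $g$, write $G(w)=(H-E_n-w/N)^{-1}$. Then $1-\mathsf R_n(w)=g^TG(w)g/N$. Using $\partial_{g_a}G=-G(e_ag^T+ge_a^T)G/N$, we find
$$\tfrac1N\operatorname{div}_g\big(G(w)g\big)=\mathsf s_n(w)\mathsf R_n(w)+\mathsf R_n'(w),$$
$$\tfrac1NG(w)g\cdot\nabla_g\mathsf s_n(w_l)=-\frac2{N^3}g^TG(w)G(w_l)^2g=2\partial_{w_l}\frac{\mathsf R_n(w)-\mathsf R_n(w_l)}{w-w_l}.$$
Gaussian integration by parts, with $\Phi$ evaluated at $\mathsf s_n$, gives the exact identity
$$\mathbb E\Big[\big((1+\mathsf s_n(w))\mathsf R_n(w)-1\big)\Phi+\mathcal D_\Phi\mathsf R_n\Big]=0.\tag{5.1}$$

Let $\chi$ be smooth, compactly supported in $\mathbb C_+$, and equal to one near $\sigma$. We apply (5.1) to $\Phi^K=\Phi\,\chi(\mathsf s(iK))$. For large $K$, we have $\operatorname{Im}\mathsf s_n^\circ(iK)>c$ on the support of $\Phi^K$.

Given $H^{(N)}$ with this property, $\operatorname{Im}\mathsf q_n(iK)=\sum_jc_jg_j^2$, where $0\le c_j\le1/K$ and $\sum_jc_j>c$. The Laplace transform of this sum at $t$ is at most $(1+2t/K)^{-cK/2}$. Its inverse second moment is therefore bounded, and
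$$\mathbb E\big[|\mathsf R_n(iK)|^2;\ \operatorname{Im}\mathsf s_n^\circ(iK)>c\big]\le C,\tag{5.2}$$
uniformly in $n$ and in large $K$.

Since $-\mathsf R_n$ is Nevanlinna, its values and derivatives at fixed points are bounded by $C_K|\mathsf R_n(iK)|$. So the integrand of (5.1) for $\Phi^K$ is bounded in $L^2$. By Step 1, (5.1) for $\Phi^K$ and (5.2) both hold for the limiting functions.

*Step 3: exchangeability closes the equation.* Return to the original model. For nonreal $w,w'$, let $\Lambda F$ be one of
$$F(w)-F(w'),\qquad F'(w),\qquad\partial_{w'}\frac{F(w)-F(w')}{w-w'}.$$
Fix $w_0\in\mathbb C_+$. We claim that $\Lambda\mathsf R$ is integrable on each event $\{\operatorname{Im}\mathsf s(w_0)\le M\}$, and that
$$\mathbb E[\Lambda\mathsf R\mid\mathsf s]=-E\,\Lambda\mathsf s.\tag{5.3}$$

Let $D_i$ be $\Lambda$ applied to $w\mapsto R_i(E_n+w/N)$. By exchangeability, $(\mathsf s_n,\Lambda\mathsf R_n)$ has the law of $(\mathsf s_n,D_i)$, where $i$ is a uniform index independent of $X$. By (2.6),
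$$\frac1N\sum_iD_i=-\Lambda\big[(E_n+\cdot/N)\,\mathsf s_n\big].$$
So it suffices to prove that $D_i$ is uniformly integrable on $\{\operatorname{Im}\mathsf s_n(w_0)\le M\}$.

Let $v_j$ be the right singular vectors of $X$. By (2.5),
$$|D_i|\le C\sum_{\lambda_j>0}\frac{N\lambda_jv_j(i)^2}{1+\hat\lambda_j^2}.$$
Since $\lambda_j=E_n+\hat\lambda_j/N$, the following hold on this event.

- The average of $|D_i|$ over $i$ is at most $C(1+M)$.
- The terms with $|\hat\lambda_j|>L$ contribute at most $C(1+\operatorname{Im}\mathsf s_n(iL))/L$ to that average. This is small in probability for large $L$.
- By Theorem C(2), w.h.p. the other terms contribute at most $C\varepsilon M$ to $N^{-1}\sum_{i\in S}|D_i|$, for every $S$ with $|S|\le\beta N$.

Take $S=\{i:|D_i|>C(1+M)/\beta\}$, and use the first bound on the exceptional events. This gives uniform integrability and proves (5.3).

*Step 4: the loop equation.* In the limiting form of (5.1) for $\Phi^K$, write $\mathsf R(w)=\mathsf R(iK)+(\mathsf R(w)-\mathsf R(iK))$. Applying (5.3), we obtain
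$$\mathbb E\Big[\Big((1+\mathsf s(w))\big(\mathsf R(iK)+E\mathsf s(iK)-E\mathsf s(w)\big)-1\Big)\Phi^K-E\,\mathcal D_{\Phi^K}\mathsf s\Big]=0.$$
Let $K\to\infty$. The terms in which $\chi$ is differentiated are $O(K^{-2})$, because $|\mathsf s'(iK)|\le\operatorname{Im}\mathsf s(iK)/K$. By (5.2) and (2.3),
$$\big(\mathsf R(iK)+E\mathsf s(iK)\big)\chi(\mathsf s(iK))\to\frac1{1+\sigma}+E\sigma=1-y\quad\text{in }L^1.$$
Also by (2.3), $(1+u)(1-y-Eu)-1=-E(u-\sigma)(u-\bar\sigma)$ for all $u\in\mathbb C$. Therefore
$$\mathbb E\big[(\mathsf s(w)-\sigma)(\mathsf s(w)-\bar\sigma)\Phi+\mathcal D_\Phi\mathsf s\big]=0.\tag{5.4}$$

*Step 5: moments.* Put $u=\mathsf s(w)$. The Nevanlinna representation gives $|\mathsf s'(w)|+|\mathsf s''(w)|\le C_w|u|$. Let $0\le\chi_0\le1$ be smooth, compactly supported in $\mathbb C$, and equal to one near $0$. For an integer $k\ge2$, use
$$\Phi=\bar u^2|u|^{2k-4}\chi_0(u/M)^{2k}$$
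in (5.4). With $V=|u|\chi_0(u/M)$, this gives
$$\mathbb EV^{2k}\le C\,\mathbb E\big[V^{2k-1}+V^{2k-2}\big],$$
where $C$ does not depend on $M$. By Hölder's inequality and Fatou's lemma, all moments of $\mathsf s(w)$ are finite. By dominated convergence, (5.4) then holds for all polynomials $\Phi$.

Let $\gamma=\operatorname{Im}\sigma=\pi\rho(E)$. By (5.4), the function $w\mapsto\gamma^{-1}(\mathsf s(w/\gamma)-\operatorname{Re}\sigma)$ satisfies the hypotheses of Theorem BH. Its poles are the limits of the points $\pi\rho(E)\hat\lambda_j$. So every subsequential limit of $\Xi_{n,E_n}$ is $\mathrm{Sine}_1$. ∎

**Proof of Theorem A.** Part 3 follows from Propositions 4.1(b) and 5.1.

Suppose that part 1 fails. Then there are a compact bulk interval $J$, an $\varepsilon>0$ and a subsequence along which
$$\mathcal B_n=\{E\in J:d(\Xi_{n,E},\mathrm{Sine}_1)>\varepsilon\}$$
has measure at least $\varepsilon$. By Proposition 4.1(a), choose $K_j\uparrow\infty$ with $\limsup_n\int_Je_n(E,K_j)\,dE<\varepsilon4^{-j}$. By Markov's inequality, there are $j(n)\to\infty$ and $E_n\in\mathcal B_n$ with $e_n(E_n,K_j)\le2^{-j}$ for $2\le j\le j(n)$. A convergent subsequence of $(E_n)$ contradicts Proposition 5.1.

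For part 2, let $\nu$ be the Gaudin–Mehta law, that is, the gap distribution of $\mathrm{Sine}_1$. Let $F\ge0$ be continuous with compact support in $[0,\infty)$. For a configuration $\Xi$, let $A_L(\Xi)$ be $L^{-1}$ times the sum of $F$ over the gaps that start in $[0,L]$.

By part 1 and the ergodicity of $\mathrm{Sine}_1$, we have $A_L(\Xi_{n,E})\to\nu(F)$ in $dE\otimes\mathbb P$-measure, as $n\to\infty$ and then $L\to\infty$. For fixed $L$, Fubini's theorem and the Marchenko–Pastur law give
$$\int_JA_L(\Xi_{n,E})\rho(E)\,dE=\frac1N\sum_{\lambda_j\in J}F\big(N\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)\big)+o_{\mathbb P}(1).$$
Also $N^{-1}\#\{j:\lambda_j\in J\}\to\int_J\rho$ in probability. Since $A_L\ge0$, the empirical gap law $\nu_n$ satisfies $\nu_n(F)\ge\nu(F)-o_{\mathbb P}(1)$. Both $\nu_n$ and $\nu$ are probability measures, so these lower bounds imply weak convergence in probability. ∎

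## 6. The hard edge

We prove Theorem B by the sampling scheme of Tao and Vu [25]. Theorem C replaces their Berry–Esseen and distance estimates. Let $A=[x_1,\dots,x_n]$.

*Step 1: invertibility.* Let $u$ be a unit vector orthogonal to $x_2,\dots,x_n$ and depending only on them. By Theorem C(1) with $E=0$, the variable $\langle x_1,u\rangle$ is asymptotically Gaussian. So the expected number of columns lying in the span of the others is $o(n)$.

On the other hand, by Theorem C(2), w.h.p. every nonzero null vector of $A$ has more than $\beta n$ nonzero coordinates. Each such coordinate gives a column in the span of the others. By Markov's inequality, $A$ is invertible w.h.p. We work on this event.

Let $b_i$ be the rows of $A^{-1}$, and put
$$M=\frac1n\sum_{i\le n}b_ib_i^T,\qquad M_k=\frac1k\sum_{i\le k}b_ib_i^T,\qquad\tau=\operatorname{tr}M.$$
The eigenvalues of $M$ are $(n^2\lambda_j)^{-1}$.

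*Step 2: the limit of $M_k$ for fixed $k$.* Let $V=\{x_{k+1},\dots,x_n\}^\perp$, with an orthonormal basis depending only on these columns. Let $Y$ be the $k\times k$ matrix of coordinates of the projections of $x_1,\dots,x_k$ onto $V$. By Theorem C(1), $Y$ converges in law to a standard Gaussian matrix $\Gamma_k$.

The vectors $b_1,\dots,b_k$ lie in $V$ and satisfy $\langle b_i,x_j\rangle=\delta_{ij}$. So their coordinates are the rows of $Y^{-1}$. Thus the nonzero eigenvalues of $M_k$ converge jointly in law to those of $(k\Gamma_k\Gamma_k^T)^{-1}$.

*Step 3: $M_k$ approximates $M$.* We have $|b_i|^2=\sum_jv_j(i)^2/(n\lambda_j)$. Given $\varepsilon$, Theorem C(2) shows that w.h.p.
$$\frac1n\sum_{i\in S}|b_i|^2\le\varepsilon\tau+\frac1{\delta n}\qquad(|S|\le\beta n).$$
This applies to $S=\{i:|b_i|^2>\tau/\beta\}$.

By exchangeability, we may replace $\{1,\dots,k\}$ in the definition of $M_k$ by a uniformly random $k$-subset. Bound the contribution of $S$ by its mean. Bound the other terms by the variance bound for sampling without replacement. We get, w.h.p.,
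$$\mathbb E\big[\|M_k-M\|_{\rm HS}+|\operatorname{tr}M_k-\tau|\ \big|\ A\big]\le4\varepsilon\tau+\frac4{\delta n}+\frac{2\tau}{\beta\sqrt k}.$$
Hence
$$\frac{\|M_k-M\|+|\operatorname{tr}M_k-\tau|}{1+\tau}\to0\tag{6.1}$$
in probability, as $n\to\infty$ and then $k\to\infty$.

In particular, for a large fixed $k$ we have $\tau\le1+2\operatorname{tr}M_k$ with probability close to one. By Step 2, $\tau$ is therefore tight. So (6.1) gives $\|M_k-M\|\to0$ in the same iterated limit.

By Weyl's inequality and Step 2, the $p$ largest eigenvalues of $M$ have the same limit law as those of $(k\Gamma_k\Gamma_k^T)^{-1}$ when $k\to\infty$. The $p$ smallest eigenvalues of $k\Gamma_k\Gamma_k^T$ converge jointly in law to finite positive limits [20]. For $p=1$, the limiting distribution function is $1-e^{-t/2-\sqrt t}$ [11]. This proves Theorem B. ∎
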